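# Amenable groups without finite decomposition complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first Grigorchuk group does not have finite decomposition complexity (FDC). It also fails straight FDC, weak FDC and asymptotic property C. Hence neither amenability nor Yu's property A implies any of these properties, even for finitely presented groups. The four properties also fail for every finitely generated branch group, for Thompson's group $F$, and for every infinite finitely generated group whose direct square embeds coarsely in it.

## 1. Introduction

Guentner, Tessera and Yu introduced FDC as a generalization of finite asymptotic dimension. They proved the stable Borel conjecture for closed aspherical manifolds whose fundamental group has it [GTY1]. We work with a weaker property, due to Dranishnikov and Zarichnyi [DZ].

A family of subsets of a metric space is *$r$-disjoint* if points in distinct members are at distance greater than $r$.

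**Definition.** A metric space $X$ has *straight FDC* (sFDC) if for every sequence $0<r_1<r_2<\cdots$ there are $N$ and families $\mathcal U_0=\{X\},\mathcal U_1,\dots,\mathcal U_N$ of subsets of $X$ such that:

- each member of $\mathcal U_{k-1}$ is the union of the members of two $r_k$-disjoint subfamilies of $\mathcal U_k$;
- the members of $\mathcal U_N$ have uniformly bounded diameter.

Countable groups always carry a proper left-invariant metric. For these groups, and for spaces of bounded geometry,

$$\text{FDC}\Rightarrow\text{weak FDC}\Rightarrow\text{sFDC}\Rightarrow\text{property A},\qquad \text{asymptotic property C}\Rightarrow\text{sFDC}.$$

See [GTY1, DZ] for the definitions and for all but the second implication. For that one, it suffices to see that metric families with sFDC are closed under weak decomposition. Given $(r_k)$, take a decomposition with $d+1$ colours at a scale larger than $r_{d+1}$. Split off one colour at each of the first $d+1$ steps, and then decompose the resulting pieces.

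### Previous results

Countable linear groups, hyperbolic groups and elementary amenable groups have FDC. The class of groups with FDC is closed under subgroups, extensions, amalgams, HNN extensions and direct unions [GTY1, GTY2]. The following questions remained open.

1. Does every countable amenable group have FDC? The elementary amenable case is in [GTY2].
2. Do the Grigorchuk group and Thompson's group $F$ have FDC, or weak FDC [NR, §5]?
3. Does property A imply weak FDC for countable groups [NR, §5]? Does it at least imply sFDC [DZ, §1]?

To my knowledge, every countable group previously known to fail FDC also fails property A. The dilation obstruction of Nicas and Rosenthal [NR, §2], which extends an example of Wu and Chen, applies to spaces such as infinite-dimensional normed spaces, and not to groups with proper metrics.

For the groups in Question 2, the known lower bounds concern dimension. The Grigorchuk group has infinite asymptotic dimension [S]; see [CZ] for related automata groups. So does $F$, and Dranishnikov and Sapir [DS] give lower bounds for its controlled dimension growth.

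### New results

We identify a connected graph with its vertex set, equipped with the path metric. Products carry the sum metric.

**Definition.** A *product tower* is a family $(X_w)$ of infinite, connected, locally finite graphs, indexed by all finite binary words $w$, together with coarse embeddings
$$f_w\colon X_{w0}\times X_{w1}\to X_w .$$
No uniformity in $w$ is required. A metric space *contains a product tower* if the root $X_\varnothing$ of some product tower embeds coarsely in it.

**Theorem A.** *A metric space that contains a product tower does not have sFDC.*

**Corollary B.** *The following groups, and all countable groups containing one of them, fail sFDC. They therefore fail FDC, weak FDC and asymptotic property C.*

1. *Every infinite finitely generated group $G$ such that $G\times G$ embeds coarsely in $G$. This includes Thompson's group $F$.*
2. *Every finitely generated branch group. This includes the first Grigorchuk group.*
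3. *The commutator subgroup of the topological full group of any infinite minimal $\mathbb Z$-subshift.*

**Corollary C.** *Each of the following classes contains a group that has property A and fails sFDC: finitely generated groups of subexponential growth, finitely presented amenable groups, and finitely generated simple amenable groups.*

Thus Questions 1–3 all have negative answers. The method also gives a coarse counterpart of Kropholler's finiteness theorem for hierarchically decomposable groups of type $FP_\infty$ [K].

**Theorem D.** *If a group of type $FP_\infty$ over $\mathbb F_2$ has sFDC, then its free abelian subgroups have bounded rank.*

### The method

The starting point is the idea of Brodskiy, Dydak and Lang [BDL]. Commuting copies of a group inside a wreath product span cubes of large dimension. A Lebesgue-type covering lemma for those cubes then obstructs efficient covers of the whole group.

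A product tower also supplies cubes of every dimension. This alone cannot obstruct FDC, since $\mathbb Z\wr\mathbb Z$ has FDC and contains every $\mathbb Z^n$. We need cubes whose $p$-dimensional cells have size bounded *in terms of $p$ alone*, whatever the dimension of the cube.

We construct chain complexes that play this role, using a modified tensor product (§5), and assemble them into one complex (§6). The covering lemma is replaced by two statements: sFDC allows every complex to be pushed into finitely many dimensions (§3), while our cubes cannot be pushed into low dimensions (§4).

Our complexes are similar to the metric complexes of Kapovich and Kleiner [KK]. The exactness condition in §4 is suggested by the theorem of Brown and Geoghegan that $H^*(F;\mathbb ZF)=0$ [BG]. The proofs of Theorems A and D use only elementary homological algebra.

## 2. Complexes over a metric space

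All vector spaces and tensor products are over $\mathbb F_2$. Balls $B(x,R)$ are closed. Augmented chain complexes have $\mathbb F_2$ in degree $-1$, and **chain maps between them are required to be the identity in degree $-1$**.

For a set $S$, let $\Delta(S)$ be the augmented chain complex of the full simplex on $S$. A basis of $\Delta_p(S)$ consists of the subsets of $S$ with $p+1$ elements. A map $\pi\colon S\to T$ induces a chain map $\pi_*$, which sends $\sigma$ to $\pi(\sigma)$ if $\pi$ is injective on $\sigma$, and to $0$ otherwise.

**Definition 2.1.** A *complex over* a metric space $X$ is an augmented chain complex
$$\cdots\to A_2\to A_1\to A_0\to\mathbb F_2$$
in which each $A_p$, $p\ge0$, has a given basis of *$p$-cells*, and each cell $c$ has a *position* $|c|\in X$. We require:

- There is at least one $0$-cell, and $\partial c=1$ for every $0$-cell $c$.
- For each $p\ge1$ there is $s_p\ge 0$ such that, for every $p$-cell $c$, the cells occurring in $\partial c$ have positions in $B(|c|,s_p)$.
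- For each $p$, only finitely many $p$-cells have positions in any given bounded set.

No acyclicity is assumed. If $f\colon Y\to X$ is a coarse embedding and $A$ is a complex over $Y$, then applying $f$ to all positions gives a complex $f_*A$ over $X$.

**Definition 2.2.** Let $A$ and $B$ be complexes over $X$. An *$m$-map* $u\colon A\to B$ consists of linear maps $u_p\colon A_p\to B_p$ for $-1\le p\le m$ such that:

- $u_{-1}=\mathrm{id}$, and $\partial u_p=u_{p-1}\partial$ for $0\le p\le m$;
- for some $R$ and every cell $c$ of degree at most $m$, the cells occurring in $u(c)$ have positions in $B(|c|,R)$.

Compositions of $m$-maps are $m$-maps. An $m$-map remains one after pushing forward by a coarse embedding.

**Definition 2.3.** Let $n\ge1$. A *realization of height $n$* of $A$ is a chain map $\varphi\colon A\to\Delta(X)$ such that:

- $\varphi_p=0$ for all $p\ge n$;
- for some $R$ and every cell $c$, the simplices occurring in $\varphi(c)$ are subsets of $B(|c|,R)$.

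A realization of height $n$ is also one of every greater height.

**Lemma 2.4.** *If there is an $n$-map $u\colon A\to B$ and $B$ has a realization $\varphi$ of height $n$, then $A$ has a realization of height $n$.*

*Proof.* Use $\varphi_pu_p$ in degrees $p\le n$ and zero in higher degrees. This is a chain map because $\varphi_nu_n=0$. The distance bounds add. ∎

## 3. Straight FDC gives realizations

**Proposition 3.1.** *If $X$ has sFDC, then every complex over $X$ has a realization of some finite height.*

We first prove a lifting lemma.

**Lemma 3.2.** *Let $\pi\colon S\to T$ be a surjection of sets and let $n\ge1$. Let $L\subset\Delta(S)$ be the subcomplex spanned by the simplices whose image under $\pi$ has at most $n$ elements. Let $D\subset\Delta(T)$ be the subcomplex spanned by the simplices with at most $n$ elements.*

*Suppose $p\ge0$, $z\in L_{p-1}$ is a cycle, and $y\in D_p$ satisfies $\partial y=\pi_*z$. Then there is $x\in L_p$ with $\partial x=z$ and $\pi_*x=y$.*

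*Proof.* Choose a section $t\colon T\to S$ of $\pi$. Then $\pi_*\colon L\to D$ has the right inverse $t_*$. For each simplex $\sigma$ of $L$, the set $\sigma\cup t\pi(\sigma)$ is again a simplex of $L$. So $t\pi$ is contiguous to the identity, and $t_*\pi_*$ is chain homotopic to the identity of $L$.

Thus $\pi_*\colon L\to D$ is a surjective homology isomorphism, and its kernel is acyclic. The cycle $z+\partial t_*y$ lies in this kernel, so it equals $\partial x'$ for some $x'$ in the kernel. Take $x=t_*y+x'$. ∎

Fix a complex $A$ over $X$, with constants $s_p$. Let $(U_i)_{i\in I}$ be an indexed family of subsets of $X$. An *$(n,R)$-labelling of $A$ by $(U_i)$* is a chain map $\varphi\colon A\to\Delta(I)$ such that:

- $\varphi_p=0$ for $p\ge n$;
- $U_i$ meets $B(|c|,R)$ whenever $i$ is a vertex of a simplex occurring in $\varphi(c)$.

The sets $U_i$ need not be bounded. The point of the next lemma is that $R'$ does not depend on them.

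**Lemma 3.3.** *Suppose $A$ has an $(n,R)$-labelling by $(U_i)_{i\in I}$. Put*
$$R'=R+s_1+\dots+s_{2n}.$$
*Let $(V_j)_{j\in J}$ be a family of subsets of $X$, and let $\pi\colon J\to I$ be a map such that, for each $i\in I$:*

- *$U_i=\bigcup_{\pi(j)=i}V_j$;*
- *each ball of radius $R'$ meets $V_j$ for at most two indices $j\in\pi^{-1}(i)$.*

*Then $A$ has a $(2n,R')$-labelling by $(V_j)_{j\in J}$.*

*Proof.* Let $\varphi$ be the given labelling. For a $p$-cell $c$ with $0\le p\le 2n$, put
$$S(c)=\{\,j\in J: V_j\cap B(|c|,\,R+s_1+\dots+s_p)\ne\emptyset\,\}.$$
Let $L(c)$ and $D(c)$ be the complexes of Lemma 3.2 for the surjection $S(c)\to\pi(S(c))$. We note two facts.

(a) If a cell $c'$ occurs in $\partial c$, then $S(c')\subset S(c)$, so $L(c')\subset L(c)$.

(b) $\varphi(c)\in D(c)$. Indeed, its simplices have at most $n$ vertices. If $i$ is such a vertex, then $U_i$ meets $B(|c|,R)$, and hence so does some $V_j$ with $\pi(j)=i$.

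We construct $\psi_p\colon A_p\to\Delta_p(J)$ for $p\le 2n$ by induction, starting with $\psi_{-1}=\mathrm{id}$, so that for every cell $c$
$$\partial\psi(c)=\psi(\partial c),\qquad \pi_*\psi(c)=\varphi(c),\qquad \psi(c)\in L(c).$$
Let $c$ be a $p$-cell. By induction and (a), $z=\psi(\partial c)$ is a cycle in $L(c)$, and $\pi_*z=\varphi(\partial c)=\partial\varphi(c)$. By (b), Lemma 3.2 applies with $y=\varphi(c)$ and supplies $\psi(c)$.

By hypothesis, $\pi$ is at most two-to-one on each $S(c)$. So every simplex of $L(c)$ has at most $2n$ vertices, and therefore has degree at most $2n-1$. It follows that $\psi_{2n}=0$. Setting $\psi_p=0$ for $p>2n$ gives a chain map, which is a $(2n,R')$-labelling. ∎

*Proof of Proposition 3.1.* Define
$$\rho_0=0,\qquad \rho_k=\rho_{k-1}+s_1+\dots+s_{2^k},\qquad r_k=2\rho_k+k .$$
These numbers depend only on $A$. Apply sFDC to $(r_k)$ to obtain $\mathcal U_0,\dots,\mathcal U_N$.

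Discard empty sets and fix a decomposition of each piece. Index the pieces at level $k$ by their chains of ancestors, starting from $X$, so that each index has a unique parent. The children of any piece at level $k-1$ form two $r_k$-disjoint families. Hence a ball of radius $\rho_k$ meets at most two of them.

Sending every $0$-cell to the single vertex gives a $(1,0)$-labelling of $A$ by $\{X\}$. By Lemma 3.3 and induction, $A$ has a $(2^N,\rho_N)$-labelling by the pieces $(U_i)_{i\in I}$ at level $N$.

Choose a point in each $U_i$, and compose the labelling with the induced chain map $\Delta(I)\to\Delta(X)$. Since the $U_i$ are uniformly bounded, the result is a realization of height $2^N$. ∎

## 4. An obstruction to realizations

Let $A$ be a complex over $X$. For $p\ge0$, let $A^p$ be the space of *finitely supported* $\mathbb F_2$-valued functions on the $p$-cells. We regard these cochains as linear forms on $A_p$. By Definition 2.1, the formula $\delta z=z\circ\partial$ defines a cochain complex
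$$A^\bullet\colon\quad 0\to A^0\to A^1\to A^2\to\cdots .$$
This cochain complex is *not* augmented. A cochain is *supported in* $Y\subset X$ if it vanishes on all cells with position outside $Y$.

**Definition 4.1.** Let $m\ge0$. The complex $A$ is *$m$-exact* if:

- $\delta\colon A^0\to A^1$ is injective;
- for every $R$ there is $R'$ such that, for all $x\in X$ and $1\le p\le m$, every $p$-cocycle supported in $B(x,R)$ is the coboundary of a cochain supported in $B(x,R')$.

This property is preserved by pushing forward along a coarse embedding. Indeed, preimages of $R$-balls have uniformly bounded diameter, and so do images of balls of any fixed radius.

**Proposition 4.2.** *An $m$-exact complex has no realization of height $m+1$.*

*Proof.* Suppose there is one. Among all realizations choose $\varphi$ whose top nonzero degree $q$ is as small as possible. Then $q\le m$. Also $q\ge0$, because $\partial\varphi(c)=1$ for every $0$-cell $c$. Let $R$ be as in Definition 2.3.

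Let $\Sigma$ be the set of $q$-simplices that occur in $\varphi(c)$ for some $q$-cell $c$, and write
$$\varphi_q(c)=\sum_{\sigma\in\Sigma}z_\sigma(c)\,\sigma .$$
Choose a vertex $x_\sigma$ of each $\sigma\in\Sigma$. Then $z_\sigma$ is a nonzero $q$-cochain supported in $B(x_\sigma,R)$. It is a cocycle, since $\varphi_q\partial=\partial\varphi_{q+1}=0$. If $q=0$, this contradicts the injectivity of $\delta$ on $A^0$.

So $q\ge1$, and we can write $z_\sigma=\delta b_\sigma$ with $b_\sigma$ supported in $B(x_\sigma,R')$. For a $(q-1)$-cell $c$ put
$$h(c)=\sum_{\sigma\in\Sigma}b_\sigma(c)\,\sigma .$$
If $b_\sigma(c)\neq0$, then $\sigma$ occurs in $\varphi(c')$ for a $q$-cell $c'$ with position in $B(|c|,R+R')$. There are finitely many such $c'$, so the sum is finite. Its simplices lie in $B(|c|,2R+R')$. By construction, $h\partial=\varphi_q$.

Define $\varphi'_p=\varphi_p$ for $p<q-1$, $\varphi'_{q-1}=\varphi_{q-1}+\partial h$, and $\varphi'_p=0$ for $p\ge q$. Then
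$$\partial\varphi'_{q-1}=\partial\varphi_{q-1},\qquad \varphi'_{q-1}\partial=\partial\varphi_q+\partial h\partial=0 .$$
So $\varphi'$ is a realization with smaller top degree, a contradiction. ∎

## 5. A modified product

The ordinary tensor product of two $m$-maps is in general only an $m$-map. We now define a product that turns two $m$-maps into an $(m+1)$-map, and also improves exactness.

For a complex $A$ over $X$, let $A_{[0,1]}$ be the two-term complex $A_1\to A_0$. Let $A_{\ge2}$ be the complex $\cdots\to A_3\to A_2$. Both keep their original degrees and are zero in all other degrees.

**Definition 5.1.** For complexes $A$ over $X$ and $B$ over $Y$, put
$$
(A*B)_p=\begin{cases}
(A_{[0,1]}\otimes B_{[0,1]})_p, & 0\le p\le2,\\[2pt]
(A_{\ge2}\otimes B_{\ge2})_{p+1}, & p\ge3 .
\end{cases}
$$
Within each of the two ranges, use the tensor product differential. Join the ranges by
$$\partial\otimes\partial\colon\ (A*B)_3=A_2\otimes B_2\longrightarrow A_1\otimes B_1=(A*B)_2 .$$
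The cells are the tensors $a\otimes b$ of cells, with positions $(|a|,|b|)$. Every $0$-cell has augmentation $1$.

In degrees $4,3,2,1,0$, the complex reads
$$
\begin{matrix}A_3\otimes B_2\\ \oplus\\ A_2\otimes B_3\end{matrix}
\ \longrightarrow\ A_2\otimes B_2\ \xrightarrow{\ \partial\otimes\partial\ }\ A_1\otimes B_1\ \longrightarrow\
\begin{matrix}A_1\otimes B_0\\ \oplus\\ A_0\otimes B_1\end{matrix}
\ \longrightarrow\ A_0\otimes B_0 .
$$
The two composites involving $\partial\otimes\partial$ vanish, because each of their terms contains $\partial^2$ in one factor. The augmentation vanishes on boundaries because it does so in $A$ and $B$. Thus $A*B$ is a complex over $X\times Y$.

**Lemma 5.2.** *Let $m\ge1$. Two $m$-maps $u\colon A\to A'$ and $v\colon B\to B'$ induce an $(m+1)$-map $A*B\to A'*B'$.*

*Proof.* If $A_i\otimes B_j$ is a summand of $(A*B)_p$ with $p\le m+1$, then $i,j\le m$. For $p\le2$ this holds because $i,j\le1$. For $p\ge3$ it holds because $i+j=p+1$ and $i,j\ge2$.

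So we may use $u_i\otimes v_j$ on each such summand. These maps preserve the augmentation and commute with $\partial\otimes1$, $1\otimes\partial$ and $\partial\otimes\partial$. They move positions by a bounded amount. ∎

For cochain complexes $K$ and $L$ in nonnegative degrees, define $K*L$ by the same formulas with the arrows reversed. Then $(A*B)^\bullet=A^\bullet*B^\bullet$.

**Lemma 5.3.** *Let $m\ge0$. If $H^p(K)=H^p(L)=0$ for $0\le p\le m$, then $H^p(K*L)=0$ for $0\le p\le m+1$.*

*Proof.* Write $Z^p$ for the space of $p$-cocycles.

*Degrees $0$ and $1$.* The two-term complexes $K^{[0,1]}$ and $L^{[0,1]}$ have cohomology only in degree $1$. By the Künneth formula, their tensor product has none in degrees $0$ and $1$.

*Degree $2$, when $m\ge1$.* The kernel of $\delta\otimes\delta$ on $K^1\otimes L^1$ is
$$Z^1(K)\otimes L^1+K^1\otimes Z^1(L)=\delta K^0\otimes L^1+K^1\otimes\delta L^0 .$$
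This is the image of $(K*L)^1$.

*Degree $3$, when $m\ge2$.* The cocycles in $K^2\otimes L^2$ form the space
$$Z^2(K)\otimes Z^2(L)=\delta K^1\otimes\delta L^1 .$$
This is the image of $\delta\otimes\delta$.

*Degrees $4\le p\le m+1$.* By the Künneth formula,
$$H^p(K*L)=\bigoplus_{\substack{i+j=p+1\\ i,j\ge2}}H^i(K^{\ge2})\otimes H^j(L^{\ge2}).$$
In each summand both indices are at most $p-1\le m$, and one of them is at least $3$. The truncation does not change cohomology in degrees at least $3$, so the corresponding factor vanishes. ∎

**Lemma 5.4.** *If $A$ and $B$ are $m$-exact, then $A*B$ is $(m+1)$-exact.*

*Proof.* Fix $R$ and $(x,y)\in X\times Y$. We first construct a subcomplex $K\subset A^\bullet$ such that:

(i) $K$ contains every cochain supported in $B(x,R)$;

(ii) $H^p(K)=0$ for $0\le p\le m$;

(iii) each $K^p$ is supported in a ball about $x$ whose radius does not depend on $x$.

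Let $V^p$ be the space of $p$-cochains supported in $B(x,R+s_1+\dots+s_p)$. Then $\delta V^{p-1}\subset V^p$. Put $K^p=V^p$ for $p\ge m$.

For $p=m,m-1,\dots,1$ in turn, use $m$-exactness to choose a primitive of each cocycle in $K^p$, supported in a ball about $x$ of radius independent of $x$. Let $K^{p-1}$ be spanned by $V^{p-1}$ and these primitives. Then $\delta K^{p-1}$ is exactly the space of cocycles in $K^p$. Also $H^0(K)=0$, since $\delta$ is injective on $A^0$. This gives (i)–(iii).

Construct $L\subset B^\bullet$ about $y$ in the same way. Then $K*L$ is a subcomplex of $(A*B)^\bullet$. By (i), it contains every cochain supported in $B((x,y),R)$. By (ii) and Lemma 5.3, every cocycle of degree $p\le m+1$ supported in that ball is zero if $p=0$, and has a primitive in $K*L$ if $p\ge1$. By (iii), this primitive is supported in a ball about $(x,y)$ whose radius does not depend on $(x,y)$. ∎

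## 6. Proof of Theorem A

Let $(X_w,f_w)$ be a product tower, and let $f\colon X_\varnothing\to X$ be a coarse embedding.

**Step 1: the cubes.** Let $Q(w,0)$ be the augmented cellular chain complex of the graph $X_w$. Position each vertex at itself and each edge at one of its endpoints. This complex is $0$-exact: a $0$-cocycle on a connected graph is constant, and a finitely supported constant function on an infinite graph is zero.

Define complexes over $X_w$ recursively by
$$Q(w,m+1)=(f_w)_*\bigl(Q(w0,m)*Q(w1,m)\bigr).$$
By Lemma 5.4 and induction, $Q(w,m)$ is $m$-exact for all $w$ and $m$.

**Step 2: comparison maps.** We claim that for all $w$ and $m\ge0$ there is an $(m+1)$-map
$$Q(w,m+1)\to Q(w,m).$$

First let $m=0$. Send each $0$-cell $a$ of $Q(w,1)$ to the vertex $u_0(a)=|a|$. Let $c$ be a $1$-cell, and write $\partial c=a_1+\dots+a_k$. The number $k$ is even, since $\partial\partial c=0$ in degree $-1$. Let $u_1(c)$ be the sum, over $i$, of a geodesic edge path in $X_w$ from $|c|$ to $|a_i|$. These paths have uniformly bounded length, and
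$$\partial u_1(c)=\sum_{i=1}^k\bigl(|c|+|a_i|\bigr)=u_0(\partial c).$$
So $u$ is a $1$-map.

Now suppose the claim holds for $m$ and all words. Apply Lemma 5.2 to the $(m+1)$-maps for $w0$ and $w1$, and push forward by $f_w$. This gives an $(m+2)$-map $Q(w,m+2)\to Q(w,m+1)$, proving the claim.

Put $Q^{(m)}=f_*Q(\varnothing,m)$. These are $m$-exact complexes over $X$, with $(m+1)$-maps
$$u^{(m)}\colon Q^{(m+1)}\to Q^{(m)}.$$

**Step 3: one complex that receives all the cubes.** Define $C_p=Q^{(p)}_p$ for $p\ge0$, keeping the cells and their positions. Use the augmentation of $Q^{(0)}$ on $C_0$. For $p\ge1$, let $\partial^C$ be the composite
$$C_p=Q^{(p)}_p\xrightarrow{\ \partial\ }Q^{(p)}_{p-1}\xrightarrow{\ u^{(p-1)}\ }Q^{(p-1)}_{p-1}=C_{p-1}.$$
On $C_p$ with $p\ge2$ we have
$$\partial^C\partial^C=u^{(p-2)}\,\partial\,u^{(p-1)}\,\partial=u^{(p-2)}u^{(p-1)}\,\partial\,\partial=0 .$$
On $C_1$ we have $\partial^C\partial^C=0$ because $u^{(0)}$ preserves the augmentation. In each degree, $\partial^C$ is a composite of two maps that move positions by a bounded amount. So $C$ is a complex over $X$.

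For $n\ge1$ and $0\le p\le n$, define
$$v_p=u^{(p)}u^{(p+1)}\cdots u^{(n-1)}\colon\ Q^{(n)}_p\to C_p ,$$
where $v_n$ is the identity. The map $v_0$ preserves the augmentation. For $1\le p\le n$, each factor of $v_p$ commutes with $\partial$ in degree $p$, so
$$\partial^Cv_p=u^{(p-1)}\,\partial\,u^{(p)}\cdots u^{(n-1)}=u^{(p-1)}u^{(p)}\cdots u^{(n-1)}\,\partial=v_{p-1}\partial .$$
Thus there is an $n$-map $Q^{(n)}\to C$ for every $n\ge 1$.

**Step 4: conclusion.** Suppose $X$ has sFDC. By Proposition 3.1, $C$ has a realization of some height $n$. By Step 3 and Lemma 2.4, so does $Q^{(n)}$. But $Q^{(n)}$ is $n$-exact, which contradicts Proposition 4.2. ∎

## 7. Applications to groups

An injective homomorphism of countable groups is a coarse embedding. So a countable group contains a product tower whenever it has infinite finitely generated subgroups $G_w$ such that each $G_w$ contains the internal direct product $G_{w0}\times G_{w1}$. One takes $X_w$ to be a Cayley graph of $G_w$. Containing a product tower also passes to countable overgroups.

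*Proof of Corollary B.* By Theorem A, it suffices to find a product tower in each case.

(1) Take every $X_w$ to be a Cayley graph of $G$. Thompson's group $F$ is infinite and finitely generated. Its elements supported in $[0,\frac12]$, and those supported in $[\frac12,1]$, form two copies of $F$ that generate their direct product.

(2) Recall the definition [BGŠ]. A branch group $G$ acts faithfully on a locally finite rooted tree in which every vertex has at least two children, and it acts transitively on each level. Let $\operatorname{rist}(v)$ be the subgroup of elements acting trivially outside the subtree rooted at $v$. For each level, the direct product of the groups $\operatorname{rist}(v)$ over that level is required to have finite index in $G$.

If $G$ is finitely generated, this product is finitely generated and infinite. Its finitely many factors are conjugate in $G$, so each is finitely generated and infinite. Choose vertices $v_w$ such that $v_{w0}$ and $v_{w1}$ are distinct children of $v_w$, and put $G_w=\operatorname{rist}(v_w)$. The first Grigorchuk group is a finitely generated branch group [BGŠ].

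(3) Let $(\Omega,T)$ be an infinite minimal subshift, with topological full group $[[T]]$. By Matui [M], the commutator subgroup $[[T]]'$ is infinite, simple and finitely generated.

For a nonempty clopen set $U\subset\Omega$, the first-return map $T_U$ is again conjugate to an infinite minimal subshift. Indeed, return times are bounded, so points of $U$ can be coded by sufficiently long central blocks at their successive returns. Extension by the identity identifies $[[T_U]]$ with the subgroup of elements of $[[T]]$ supported in $U$.

Choose nonempty clopen sets with $U_\varnothing=\Omega$ and $U_w=U_{w0}\sqcup U_{w1}$, and put $G_w=[[T_{U_w}]]'$. The subgroups $G_{w0}$ and $G_{w1}$ of $G_w$ have disjoint supports, so they generate their direct product. ∎

*Proof of Corollary C.* The first Grigorchuk group has subexponential growth [G1], so it is amenable. It embeds in a finitely presented amenable group, namely the ascending HNN extension constructed in [G2]. The finitely generated simple groups in Corollary B(3) are amenable by Juschenko and Monod [JM]. All these groups have property A, as every finitely generated amenable group does [Y]. They fail sFDC by Corollary B. ∎

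*Proof of Theorem D.* Let $C\to\mathbb F_2$ be a resolution by finitely generated free $\mathbb F_2G$-modules, with $C_0=\mathbb F_2G$ and the usual augmentation. Take as cells the translates $ge$ of the free generators $e$, with $|ge|=g$. This makes $C$ a complex over $G$. By Proposition 3.1, it has a realization of some height $n$.

Suppose $\mathbb Z^n\le G$. Let $A$ be the augmented chain complex of the standard cubulation of $\mathbb R^n$, positioned equivariantly in $\mathbb Z^n$. The cohomology of $A^\bullet$ is $H_c^*(\mathbb R^n;\mathbb F_2)$, which vanishes below degree $n$. Only finitely many cochains are supported in a given ball, so translation invariance gives the uniform bounds in Definition 4.1. Thus $A$ is $(n-1)$-exact, and it remains so as a complex over $G$.

Since $A$ is free over $\mathbb F_2\mathbb Z^n$ in nonnegative degrees and $C$ is acyclic, there is a $\mathbb Z^n$-equivariant chain map $A\to C$. It moves positions by a bounded amount, because $A$ has finitely many orbits of cells. By Lemma 2.4, $A$ has a realization of height $n$. This contradicts Proposition 4.2. So every free abelian subgroup of $G$ has rank less than $n$. ∎

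These results do not decide whether $F$ has property A, or whether sFDC implies FDC.
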